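\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{MProposition}{Main Proposition}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\numberwithin{equation}{section}
\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\e{\varepsilon}\def\id{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\title[Hyperbolic diffeomorphisms near the identity]{Hyperbolic diffeomorphisms $C^\infty$ near the identity: existence in dimension at least three, and an obstruction on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every compact Riemannian manifold of dimension at least three, the identity is a $C^\infty$ limit of volume preserving diffeomorphisms with nonzero Lyapunov exponents almost everywhere and infinitely many ergodic components, all open (mod 0) and Bernoulli. The bound on the dimension is sharp: every area preserving diffeomorphism of the two-sphere that is $C^\infty$ close to the identity has zero exponents on a set of positive area.
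\end{abstract}

\maketitle

\section{Introduction}

A smooth volume preserving diffeomorphism is called \emph{hyperbolic} if its Lyapunov exponents are nonzero almost everywhere. By a theorem of Pesin \cite{P}, such a map has finitely or countably many ergodic components. Dolgopyat, Hu and Pesin \cite{DHP} showed, on $\T^3$, that the number can be infinite. Hu and Talitskaya \cite{HT} then found examples arbitrarily $C^1$ close to the identity on a particular four-manifold, the product of a circle with the unit tangent bundle of a hyperbolic surface. Here we obtain such examples on every manifold of dimension at least three and in the $C^\infty$ topology. We also prove that there are none on the two-sphere.

Every compact manifold of dimension at least two carries a hyperbolic diffeomorphism, by Katok \cite{K} and Dolgopyat and Pesin \cite{DP}, but these theorems do not control the distance to the identity. Berger and Turaev \cite{BT} found area preserving maps of the disc, $C^\infty$ close to the identity, with nonzero exponents on a set of positive area. The closest result to ours is due to Berger, Gourmelon and Helfter \cite{BGH}. On manifolds of the form $\T\times M$, they construct maps $C^\infty$ close to the identity that are ergodic and hyperbolic for \emph{some} smooth volume. That volume is produced together with the map, and they leave the conservative version of their renormalization theorem open. In our theorem both the manifold and the volume are prescribed.

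Like \cite{HT}, we perturb the time-one map of a slow flow, and like \cite{BGH}, we study it through the return map to a thin domain. There are two difficulties. First, a general manifold offers no partially hyperbolic flow to start from. We fill it, up to a null set, with copies of one block, glued along tori and run at different speeds. The block comes from Katok's quotient of a toral automorphism \cite{K}, blown up as in \cite{KL,BT}. Since the automorphism is not slowed down, the return map lifts to a smooth skew product over a linear Anosov map. Second, $\dim M-2$ zero exponents must be removed by a $C^\infty$ small perturbation. We remove them in pairs by the invariance principle of \cite{ASV}, in the spirit of \cite{AV,OP}. If one is left over, we use a perturbation of the type introduced by Shub and Wilkinson \cite{SW}.

The obstruction on the sphere comes from KAM theory, although no twist or Diophantine condition is assumed. It should be compared with the almost reducibility theorem of Avila and Krikorian, reported in \cite[Section 3]{FK}, and with the rigidity theorems of \cite{AFLXZ}. Those results concern pseudo-rotations, and the first also proceeds by renormalization near rotations. Ours applies to all area preserving maps near the identity. It shows that, on the sphere, the positive area in the theorem of Berger and Turaev cannot be improved to full area.

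\section{Statement of Results}

\begin{TheoremA}
Let $M$ be a compact Riemannian manifold of dimension $n\ge3$. Every $C^\infty$ neighborhood of the identity contains a $C^\infty$ diffeomorphism $f$ such that:
\begin{enumerate}
\item $f$ preserves the Riemannian volume $\mu$;
\item all Lyapunov exponents of $f$ are nonzero $\mu$-almost everywhere;
\item $f$ has countably infinitely many ergodic components, each equal $\pmod 0$ to a connected open set;
\item $f$ is Bernoulli on each component.
\end{enumerate}
\end{TheoremA}

\begin{TheoremB}
There are $r\in\mathbb N$ and $\delta_0>0$ such that every area preserving $C^\infty$ diffeomorphism $f$ of $S^2$ with $\|f-\id\|_{C^r}\le\delta_0$ has at least one of the following properties:
\begin{enumerate}
\item[(a)] for some $m\ge1$, a set of positive area is a disjoint union of $f^m$-invariant $C^1$ circles, on each of which $f^m$ is $C^1$ conjugate to an irrational rotation;
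\item[(b)] $f^{q_j}\to\id$ in the $C^1$ topology for some sequence $q_j\to\infty$.
\end{enumerate}
In particular, $f$ has zero Lyapunov exponents on a set of positive area, and $f$ is not mixing.
\end{TheoremB}

Theorem A is proved in Sections 3--6 and Theorem B in Sections 7--8. We do not decide whether the conclusion of Theorem A holds on the torus or on surfaces of higher genus.

\section{Construction}

We deduce Theorem A from the Main Proposition of Section 4. It provides a manifold $B$ bounded by four tori $\Sigma_0,\dots,\Sigma_3$, and vector fields $Y_*,Y_0,\dots,Y_3$ on $B$. A \emph{block} is the image of an embedding $B\to\operatorname{int}M$ with constant Jacobian.

We use the following normalization. If a volume has density $\rho(\zeta,I)$ in collar coordinates $(\zeta,I)$ near a hypersurface $I=0$, then it has constant density $\bar\rho$ after $I$ is replaced by
\begin{equation}\label{normal}
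\bar\rho^{\,-1}\int_0^I\rho(\zeta,s)\,ds .
\end{equation}
The torus $\T^{n-1}$ embeds in $\R^n$. By \eqref{normal} and part (2) of the Main Proposition, $B$ embeds in $\R^n$ with constant Jacobian. Apply Vitali's covering theorem to homothetic copies of the image, in volume preserving charts. We find that every nonempty open subset of $M$ contains finitely many disjoint blocks covering at least half of its volume.

Start with one block and repeat two operations.

First, attach a new block to each boundary torus $\Sigma$ that so far belongs to only one block. To do this, extend the collar coordinates of that block to $\T^{n-1}\times(-\eta,0]$, keeping the Jacobian constant by \eqref{normal}. Then compose the embedding in part (2) with $(\zeta,I)\mapsto(\zeta,-\eta I)$. For small $\eta$, the new blocks are pairwise disjoint, and each meets the old ones only along its torus $\Sigma$.

Second, add finitely many disjoint blocks in the remaining open set, covering at least half of its volume.

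We obtain blocks $B_1,B_2,\dots$ with disjoint interiors and with union of full volume. Each boundary torus $\Sigma$ belongs to exactly two blocks, whose collar coordinates near $\Sigma$ are related by $(\zeta,I)\mapsto(\zeta,\kappa I)$ with $\kappa<0$.

Let $V_i$ be the copy of $Y_*$ on $B_i$. Let $V_\Sigma$ be given, on each of the two blocks containing $\Sigma$, by the copy of the field $Y_j$ that belongs to $\Sigma$. Extend these fields by zero. By part (1), they are smooth and divergence free on $M$. Set
$$
V=\sum_i q_i^{-1}V_i+\sum_\Sigma c_\Sigma V_\Sigma ,
$$
where the $q_i$ are large integers and $0<c_\Sigma<q_i^{-1}$ whenever $\Sigma\subset B_i$. If the coefficients are small and decrease fast enough, the series converge in $C^\infty$ and $V$ is as small as we wish. Its time-one map $S$ preserves $\mu$ and every block.

By part (3), there are volume preserving diffeomorphisms $h_i$ of $M$, supported in $\operatorname{int}B_i$, such that $S\circ h_i$ is hyperbolic and Bernoulli on $B_i$. Choose them so close to the identity that their infinite composition converges in $C^\infty$ to a diffeomorphism $h$ close to the identity. Then $f=S\circ h$ has the properties listed in Theorem A, with ergodic components $\operatorname{int}B_i$. \qed

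\section{Main Proposition}

\begin{MProposition}
Let $n\ge3$. There is a compact connected $n$-manifold $B$, with a smooth volume and four boundary components $\Sigma_0,\dots,\Sigma_3$, each having collar coordinates $(\zeta,I)\in\T^{n-1}\times[0,I_0]$ in which the volume has constant density. There are divergence free $C^\infty$ vector fields $Y_*,Y_0,\dots,Y_3$ on $B$, tangent to $\partial B$, such that the following holds.
\begin{enumerate}
\item $Y_*$ vanishes near $\partial B$, and $Y_j$ vanishes near $\Sigma_i$ for $i\ne j$. Near $\Sigma_j$, the field $Y_j$ agrees with a smooth field on $\T^{n-1}\times\R$ that is independent of $j$ and invariant under $(\zeta,I)\mapsto(\zeta,\kappa I)$ for all $\kappa\ne0$.
\item There is an embedding $B\to\T^{n-1}\times[0,1)$ with constant Jacobian which has the form $(\zeta,I)\mapsto(\zeta,\kappa I)$ near $\Sigma_0$.
\item Let $q$ be a sufficiently large integer, let $0<c_j<q^{-1}$, and let $S$ be the time-one map of $q^{-1}Y_*+\sum_jc_jY_j$. There are volume preserving diffeomorphisms $h_\e$, supported in a fixed compact subset of $\operatorname{int}B$ and tending to $\id$ in $C^\infty$ as $\e\to0$, such that $S\circ h_\e$ is hyperbolic and Bernoulli for all small $\e>0$.
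\end{enumerate}
\end{MProposition}

\begin{proof}
Put $d=n-2$. Let $A$ be a positive power of $\left(\begin{smallmatrix}13&8\\8&5\end{smallmatrix}\right)$, acting on $\T^2$. In orthonormal eigencoordinates, $A(u,s)=(\lambda u,\lambda^{-1}s)$ with $\lambda>1$. The map $A$ fixes each point of the four-point set $E=\{x\in\T^2:x=-x\}$. We take the power so large that $A$ has fixed points $p_1,\dots,p_d,p'_1,\dots,p'_{d-1}$ outside $E$ which are pairwise distinct up to sign. Choose a smooth even map $b:\T^2\to\R^{d-1}$ that vanishes near $E$ and at every $p_j$, and sends the $p'_j$ to a basis.

\smallskip
\emph{Construction of $B$.}
The quotient $(\T^2\setminus E)/\pm$ is a sphere with four punctures. Near a puncture, write $u+is=\varrho e^{i\vartheta}$ and set $\phi=2\vartheta$, $I=\varrho^2/4$. The area form is $dI\wedge d\phi$, and $A$ is the time-one map of the flow $Z^t$ of
$$
Z=\ell\,(I\cos\phi\,\partial_I-\sin\phi\,\partial_\phi),\qquad \ell=2\log\lambda .
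$$
Adding the four circles $I=0$ gives a compact surface $P$ on which $A$ is an area preserving diffeomorphism.

Let $G(x,\eta)=(Ax,\eta+b(x))$ on $P\times\T^{d-1}$, and let
$$
B=(P\times\T^{d-1}\times\R)/\big((y,t+1)\sim(Gy,t)\big)
$$
with the product volume. Let $Y$ be the suspension field. Near a boundary component use the coordinates $(Z^tx,\eta,t\bmod1)$. They define a collar with $\zeta=(\phi/2\pi,\eta,t)$, in which the volume has constant density and $Y=\partial_t+Z$. This formula is invariant under $I\mapsto\kappa I$. We take $I_0$ so small that the collars are disjoint and miss the orbits over all $p_j$ and $p_j'$.

\smallskip
\emph{Construction of the vector fields.}
For any function $g(I)$, the field
$$
Y[g]=g'(I)(\partial_t-\ell\sin\phi\,\partial_\phi)+\ell g(I)\cos\phi\,\partial_I
$$
is divergence free. It is linear in $g$ and equals $Y$ when $g(I)=I$. Fix a smooth nondecreasing function $\beta$ which vanishes near $0$ and equals $I$ for $I\ge I_0/2$. Let $Y_*=Y[\beta]$ in the collars and $Y_*=Y$ elsewhere. Let $Y_j=Y-Y_*$ in the collar of $\Sigma_j$ and $Y_j=0$ elsewhere. This gives (1).

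\smallskip
\emph{Construction of the embedding.}
Fill with discs the holes of $P$ that correspond to $\Sigma_2$ and $\Sigma_3$. By cutting off $Z$ on the side $I<0$, extend $A$ to the resulting annulus. The extension preserves the orientation and each boundary circle, so it is isotopic to the identity. Since $b$ takes values in $\R^{d-1}$, the same is true of the extension of $G$. Its mapping torus is therefore diffeomorphic to $\T^{n-1}\times[0,1/2]$, with $\Sigma_0$ corresponding to $\T^{n-1}\times\{0\}$. After composing with a diffeomorphism of the first factor and using uniqueness of collars, we have an embedding of $B$ that equals $(\zeta,I)$ near $\Sigma_0$.

Let $\bar\rho$ be its mean Jacobian. The changes of coordinates \eqref{normal} near $\partial B$ extend to a diffeomorphism of $B$. Precomposing with its inverse makes the Jacobian equal to $\bar\rho$ near $\partial B$, and the embedding equal to $(\zeta,\bar\rho I)$ near $\Sigma_0$. Moser's theorem \cite{M2}, with compact support in $\operatorname{int}B$, then makes the Jacobian constant. This gives (2).

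\smallskip
\emph{The first return map.}
In the collar of $\Sigma_j$, the field in (3) is $q^{-1}Y[g_j]$, where
$$
g_j(I)=qc_jI+(1-qc_j)\beta(I),\qquad 0<g_j'\le\max\beta' .
$$
The maps $I\mapsto g_j(I)$ in the collars, extended by the identity, define a diffeomorphism of $B$. It carries our field to $vY$, where $v=q^{-1}g_j'\circ g_j^{-1}$ in the collars and $v=q^{-1}$ elsewhere. It carries the volume to $(qv)^{-1}$ times the volume. Note that $v=c_j$ near $\Sigma_j$.

Thus our flow, with its volume, is the special flow over $G$ with a smooth roof function $R(x)$. We have $R\ge2$ if $q$ is large. Moreover, $R=q$ at all $p_j$ and $p'_j$, and $R=1/c_j>q$ near the $j$th boundary circle. So $R$ lifts to a smooth even function on the whole of $\T^2$.

Let $\theta_1$ be the time coordinate of the special flow, let $\theta=(\theta_1,\eta)$, and let $\Delta=\{0\le\theta_1<1\}$. Up to null sets, $\Delta$ is the quotient of $N=\T^2\times\T^d$ by $\iota(x,\theta)=(-x,\theta)$. The first return map of $S$ to $\Delta$ is the quotient of
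$$
F_0(x,\theta)=(Ax,\theta+\alpha(x)),\qquad \alpha=(-R,b):\T^2\to\R^d .
$$
The values of $\alpha$ at $0$, $p_j$ and $p'_j$ show that
\begin{gather}
\text{the values of $\alpha$ at the fixed points of $A$ affinely span $\R^d$},\label{span}\\
\alpha(p_j)\in\Z^d\quad\text{for }j=1,\dots,d.\label{integer}
\end{gather}

In Section 6 we define volume preserving diffeomorphisms $h_\e\to\id$ of $N$. They commute with $\iota$ and are supported in a fixed compact subset of $\{x\notin E,\ \theta_1\ne0\}$. Hence they define diffeomorphisms of $B$ supported in the interior of $\Delta$. Every orbit of $f=S\circ h_\e$ meets $\Delta$, the return time $\tau$ is bounded, and the return map is the quotient of $F=F_0\circ h_\e$. By Propositions \ref{erg} and \ref{hyp}, $F$ is ergodic and hyperbolic for small $\e>0$. So $f$ is ergodic. The metrics coming from $N$ and from $B$ are comparable on compact subsets of the interior of $\Delta$. By recurrence, the exponents of $f$ are those of $F$ divided by the mean of $\tau$. So $f$ is hyperbolic.

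By \cite{P}, applied on the double of $B$, to which $f$ extends smoothly, $f$ is Bernoulli up to a finite cyclic permutation. To exclude a nontrivial permutation, suppose that $\psi\circ f=\omega\psi$ with $\psi\not\equiv0$ and $\omega^m=1$. Lift $F$ to a map $\hat F$ of $\T^2\times(\R/m\Z)\times\T^{d-1}$, using the real function $-R$ and the lift of $h_\e$ near the identity. Let $e_1$ be the unit vector along $\theta_1$. For $z$ with $0\le\theta_1<1$ we have $\hat Fz=Fz-\tau(z)e_1$, where $Fz$ is also represented with $0\le\theta_1<1$. Hence the function $\hat\psi(z+ke_1)=\omega^k\psi(z)$ is $\hat F$-invariant. By Proposition \ref{erg} it is constant, so $\omega=1$. This gives (3).
\end{proof}

\section{Ergodicity}

A partially hyperbolic diffeomorphism is \emph{accessible} if any two points are joined by an \emph{$su$-path}, that is, a finite chain of arcs in strong stable and strong unstable leaves. Burns and Wilkinson \cite{BW2} proved that a $C^2$ volume preserving, partially hyperbolic, center bunched and accessible diffeomorphism is ergodic. The map $F_0$ is partially hyperbolic and isometric on its center leaves $\{x\}\times\T^d$. Thus all $C^1$ nearby maps are partially hyperbolic and center bunched.

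\begin{Proposition}\label{erg}
Assume \eqref{span}. Let $F$ be a volume preserving $C^\infty$ diffeomorphism of $N$, sufficiently $C^1$ close to $F_0$ and equal to $F_0$ on $\{0\}\times\T^d$. Then $F$, and every lift of $F$ to a connected finite cover, is accessible and ergodic.
\end{Proposition}

\begin{proof}
We use a degree argument of the kind found in \cite{BW1}, working in $\R^2\times\R^d$. A \emph{polygon} is a path in $\R^2$ with finitely many sides, each parallel to an eigendirection of $A$. A polygon $\gamma$ lifts to $su$-paths of $F_0$, along which $\theta$ changes by a vector $w(\gamma)$ independent of the lift. By Lemma \ref{loops} below, there are closed polygons $\gamma_1,\dots,\gamma_d$ based at $0$ such that the $w(\gamma_j)$ form a basis.

By the stability of normally hyperbolic foliations \cite{HPS}, $F$ is dynamically coherent and is semiconjugate to $A$ by a map close to the projection. The fibers of this map are the center leaves, and it sends strong leaves homeomorphically onto eigenlines. Hence polygons also lift to $su$-paths of $F$. The lifts depend continuously on $F$, on the vertices and on the initial point. The center leaf over $0$ is still $\{0\}\times\R^d$.

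Given $\sigma\in\R^d$, form a polygon as follows. For $j=1,\dots,d$ in turn, traverse $\gamma_j$ exactly $\lfloor\sigma_j\rfloor$ times (backwards if this number is negative), and then traverse its dilate by the factor $\sigma_j-\lfloor\sigma_j\rfloor$. Let $(0,\Psi_F(\sigma))$ be the endpoint of the lift starting at $(0,0)$. The map $\Psi_F$ is continuous, and $|\Psi_{F_0}(\sigma)-\sum\sigma_jw(\gamma_j)|\le C$ for all $\sigma$.

Fix a large cube centered at $0$. For $F$ near $F_0$, the same estimate holds on this cube with $C+1$ in place of $C$. By degree theory, the image of $\Psi_F$ contains $[-2,2]^d$. Translations by $\Z^d$ preserve the strong foliations, so $\{0\}\times\R^d$ lies in one accessibility class. Every point is joined to this leaf by the lift of a polygon. Hence any two points of the universal cover are joined by an $su$-path, and \cite{BW2} applies on every finite cover.
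\end{proof}

\begin{Lemma}\label{loops}
The vectors $w(\gamma)$, for closed polygons $\gamma$ based at $0$, span $\R^d$.
\end{Lemma}

\begin{proof}
Let a linear form $\xi$ vanish on all of them. Then $\Phi(y)=\xi(w(\gamma))$, where $\gamma$ is a polygon from $0$ to $y$, is well defined on $\R^2$. The strong foliations are invariant under $F_0$ and under integer translations, so
$$
\Phi(Ay)=\Phi(y)+\xi(\alpha(y)-\alpha(0)),\qquad \Phi(y+k)=\Phi(y)+\Phi(k)\quad(k\in\Z^2).
$$
Thus $\Phi|_{\Z^2}$ is additive and $A$-invariant, hence zero. So $\Phi$ is periodic, and $\xi(\alpha(p)-\alpha(0))=0$ at every fixed point $p\in\T^2$. By \eqref{span}, $\xi=0$.
\end{proof}

\section{Hyperbolicity of the Map $F$}

Group the coordinates as $\theta=(\theta^1,\dots,\theta^{\lceil d/2\rceil})$, with $\theta_1$ in the first group. Each $\theta^j$ lies in $\T^2$, except that $\theta^1=\theta_1$ if $d$ is odd. Let $o=(\frac12,\frac12)$. Choose small discs $U_j$ around $p_j$ such that the closures of all $\pm U_j$ are disjoint and miss $E$. We define $h_\e$ over each $U_j$, extend it over $-U_j$ so that it commutes with $\iota$, and let it be the identity elsewhere.

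\smallskip
\emph{If $\theta^j\in\T^2$.}
Let $\chi$ be a smooth even function supported in $[-\frac14,\frac14]$, with $\chi(0)=1$ and $\chi'<0$ on $(0,\frac14)$. Let $\chi_j$ be smooth and compactly supported in $U_j$, with $\chi_j(p_j)=1$. The map $h_\e$ rotates $\theta^j$ about $o$ by the angle
$$
\e\,\chi_j(x)\,\chi(\theta_1-\tfrac12)\,\chi(|\theta^j-o|)
$$
and fixes the other coordinates. The factor $\chi(\theta_1-\frac12)$ is omitted if $j=1$.

\smallskip
\emph{If $j=1$ and $d$ is odd.}
Center $(u,s)$ at $p_1$. Let $\Xi(x,\theta_1)$ be smooth, compactly supported in $U_1\times(0,1)$, and equal to $u(\theta_1-\frac12)$ near $(p_1,\frac12)$. The map $h_\e$ is the time-$\e$ map of $(\partial_{\theta_1}\Xi)\,\partial_u-(\partial_u\Xi)\,\partial_{\theta_1}$.

\smallskip
These maps preserve volume and have the supports required in Section 4.

\begin{Proposition}\label{hyp}
For small $\e>0$, the map $F=F_0\circ h_\e$ is hyperbolic.
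\end{Proposition}

\begin{proof}
The variables $(x,\theta^1)$ define a factor $F_1$ of $F$. The new value of $\theta^j$ depends only on $(x,\theta^1,\theta^j)$. So $DF$ is block triangular, and its exponents are those of the diagonal blocks. For each $\theta^j\in\T^2$ there is a block $C_j=\partial(\theta^j\circ F)/\partial\theta^j$ with values in $SL(2,\R)$. The remaining block is $A$ if $d$ is even, and $DF_1$ if $d$ is odd. The next two lemmas complete the proof.
\end{proof}

\begin{Lemma}
The exponents of the cocycle $C_j$ over $F$ are nonzero.
\end{Lemma}

\begin{proof}
We use the invariance principle of Avila, Santamaria and Viana \cite{ASV}. Let $C$ be a smooth fiber bunched $SL(2,\R)$ cocycle over a $C^2$ volume preserving, partially hyperbolic, center bunched and accessible diffeomorphism $F$. If its exponents vanish, then there is a weak$^*$ continuous family of probability measures $m_z$ on the projective line with $C(z)_*m_z=m_{Fz}$ for all $z$.

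The cocycle $C_j$ is close to the identity, so it is fiber bunched. Suppose that it has such a family. Consider the two-torus on which $x=p_j$ and all coordinates of $\theta$ outside $\theta^j$ equal $\frac12$. By \eqref{integer}, it is $F$-invariant. In polar coordinates about $o$, the map $F$ acts on it by
$$
(\varrho,\vartheta)\mapsto(\varrho,\vartheta+\e\chi(\varrho)),
$$
and $C_j$ is the derivative of this map.

Take a point $z$ with $0<\varrho<\frac14$, and $k_i\to\infty$ with $F^{k_i}z\to z$. The $k$th iterate fixes $\partial_\vartheta$ and sends $\partial_\varrho$ to $\partial_\varrho+k\e\chi'(\varrho)\partial_\vartheta$. So the images of any direction at the times $k_i$ converge to the direction of $\partial_\vartheta$ at $z$. By continuity, $m_z$ is the Dirac mass at this direction. These masses have no limit as $z$ tends to $o$, a contradiction.
\end{proof}

\begin{Lemma}
If $d$ is odd, the diffeomorphism $F_1$ of $\T^3$ is hyperbolic.
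\end{Lemma}

\begin{proof}
We compare the unstable exponent with the growth of unstable curves, as in \cite{SX}. The first component of $\alpha$ satisfies \eqref{span} with $d=1$. So $F_1$ is accessible and ergodic by Proposition \ref{erg}.

The derivative $DF_1$ multiplies the form $ds$ by $\lambda^{-1}$. It therefore preserves the plane field $\ker ds$, has determinant $\lambda$ on it, and $E^u\subset\ker ds$. Define a positive H\"older function $J$ by $du(DF_1v)=J\,du(v)$ for $v\in E^u$, and put $\psi=\log(J/\lambda)$. The exponents of $F_1$ are
$$
-\log\lambda,\qquad \int\log J>0,\qquad -\int\psi .
$$
Suppose that $\int\psi=0$, and let $S_k=\sum_{i<k}\psi\circ F_1^i$.

On the universal cover, $u\circ F_1-\lambda u$ is bounded. So the $k$th image of an unstable arc of bounded length has $u$-length $O(\lambda^k)$. In other words, the integral of $e^{S_k}\,|du|$ over such an arc is bounded uniformly in $k$. The conditional measures of volume on unstable plaques have bounded densities, so $\sup_k\int e^{S_k}<\infty$. Since $\int S_k=0$, the sequence $S_k$ is bounded in $L^1$.

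The averages $\Phi_k=k^{-1}(S_1+\dots+S_k)$ are then bounded in $L^1$, and $\Phi_k-\Phi_k\circ F_1\to\psi$ almost everywhere by the ergodic theorem. By Koml\'os's theorem \cite{Ko}, the Ces\`aro means of some subsequence of $(\Phi_k)$ converge almost everywhere. Their limit is a measurable solution of $\psi=\Phi-\Phi\circ F_1$.

For a H\"older function over a $C^2$ volume preserving, partially hyperbolic, center bunched and accessible map, a measurable solution of this equation agrees almost everywhere with a continuous solution \cite[Theorem A, III]{W}. Hence $\psi$ vanishes at every fixed point. But $(p_1,\frac12)$ is fixed by \eqref{integer}, and there $J=\lambda e^\e$. This contradiction shows that $\int\psi\ne0$.
\end{proof}

\section{Zero Exponents on the Sphere}

The notation of the last two sections is independent of the preceding ones. We regard maps of $S^2$ as $\R^3$-valued functions and write $\|\cdot\|_k$ for the $C^k$ norm. We use the following form of the twist theorem \cite{M1,L,Po}.

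\smallskip
\noindent\textbf{Twist theorem.} \emph{There are an integer $l\ge4$ and $\kappa>0$ with the following property. If an exact symplectic $C^\infty$ embedding $\T\times[-1,1]\to\T\times\R$ is $\kappa$-close in $C^l$ to $(\vartheta,y)\mapsto(\vartheta+\beta+y,y)$ for some $\beta$, then a set of positive area is a disjoint union of invariant $C^1$ circles on which the map is $C^1$ conjugate to irrational rotations.}
\smallskip

We choose, in this order, a large integer $D$, a much larger integer $K\ge\max\{l,3D\}$, the order $r=12K$, and a small $\e_0>0$. For $0<\e\le\e_0$, put
$$
L=\e^{-3},\qquad\delta=\e^D .
$$
The letter $a$ denotes positive \emph{absolute} constants, which may change from one occurrence to the next. They never depend on $D$, on $K$, or on the order $k$ of a derivative. The constants implied by $\lesssim$ may depend on $D$, $K$ and $k$, but not on $\e$ or on the map.

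We use the interpolation inequalities for $C^k$ norms and the composition estimate
\begin{equation}\label{comp}
\|u\circ w\|_k\lesssim\|u\|_k\|w\|_1^k+\|u\|_1\|w\|_k\qquad(k\ge1);
\end{equation}
see \cite[Appendix A]{H}. It implies that, uniformly in $m$,
\begin{equation}\label{many}
\sum_{j=1}^m\|u_j-\id\|_1\le1\quad\Longrightarrow\quad
\|u_m\circ\dots\circ u_1-\id\|_k\lesssim\sum_{j=1}^m\|u_j-\id\|_k .
\end{equation}
Indeed, the partial compositions $w_j$ have bounded $C^1$ norms. Applying \eqref{comp} to $w_j-w_{j-1}=(u_j-\id)\circ w_{j-1}$ and using the discrete Gronwall inequality gives \eqref{many}.

An area preserving $C^\infty$ diffeomorphism $g$ of $S^2$ is \emph{admissible of size $\e$} if
$$
0<\e=\|g-\id\|_0\le\e_0,\qquad\|g\|_r\le\e^{-r/8}.
$$
By interpolation, such a map satisfies
\begin{equation}\label{interp}
\|g-\id\|_k\lesssim\e^{1-k/4}\qquad(0\le k\le r).
\end{equation}

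\begin{Proposition}\label{step}
Let $g$ be admissible of size $\e$. Either $g$ has property {\rm(a)} of Theorem B, or some iterate $g^q$, $q\ge1$, is the identity or is admissible of size at most $\e^2$.
\end{Proposition}

\begin{proof}[Proof of Theorem B]
If $\delta_0$ is small, $f$ is the identity or is admissible. Suppose that (a) fails. Then it fails for all iterates of $f$, and we can apply Proposition \ref{step} repeatedly. Either $f$ is periodic, or it has admissible iterates with sizes tending to zero. By \eqref{interp}, (b) holds in both cases.

Under (b), the norms $\|Df^{q_j}\|$ are bounded, so the exponents vanish almost everywhere. Also $f$ is not mixing, since $f^{q_j}\to\id$. Under (a), the exponent tangent to each circle is zero, and so is the other one, because area is preserved. Moreover, $f^m$ preserves the discs bounded by these circles, so $f$ is not mixing.
\end{proof}

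\begin{proof}[Proof of Proposition \ref{step}]
Lemma \ref{flow} gives a Hamiltonian $H$, with vector field $X$ and flow $\varphi^t$, such that
\begin{gather}
\|X\|_0\ge\e/2,\qquad\|X\|_3\le1,\qquad\|X\|_k\lesssim\e^{-k}\ \text{ for all }k,\label{X}\\
g=\varphi^1\circ e,\qquad\|e-\id\|_l\le\e^K.\label{err}
\end{gather}
For every $m\ge1$,
\begin{equation}\label{prod}
g^m=\varphi^m\circ e_{m-1}\circ\dots\circ e_0,\qquad e_j=\varphi^{-j}\circ e\circ\varphi^j .
\end{equation}

For a nonconstant closed orbit of $X$, let $T$ be its period, $v$ the minimum of $|X|$ on it, and $T'$ the derivative of the period with respect to $H$ among nearby orbits. We always have $T\gtrsim1$, because in a short time the velocity changes only by a small fraction of itself. Call the orbit \emph{twisting} if
$$
T\le L,\qquad v\ge\delta,\qquad|T'|\ge\delta .
$$
If there is a twisting orbit, $g$ has property (a) by Lemma \ref{twist}. Otherwise, Lemma \ref{periodic} gives $T_0$ with $1\lesssim T_0\le L/2$ such that
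\begin{equation}\label{per}
\|\varphi^{T_0}-\id\|_0\le\delta\e^{-a},\qquad\|\varphi^t\|_1\le\e^{-a}\quad(|t|\le L).
\end{equation}

We first bound the higher derivatives of the flow. Let $\Lambda=L\e^{-a}$, with $a$ as in \eqref{per}. For $k\ge2$, the derivative $D^k\varphi^t$ solves the variational equation with forcing terms $D^jX(D^{k_1}\varphi^t,\dots,D^{k_j}\varphi^t)$, where $j\ge2$ and $\sum k_i=k$. Variation of constants and induction give $\|\varphi^t\|_k\lesssim\Lambda^{4k-3}$ for $|t|\le L$, since $\Lambda\cdot\Lambda^j\cdot\Lambda^{4k-3j}\le\Lambda^{4k-3}$. Thus $\|\varphi^t\|_k\lesssim\e^{-ak}$ for $|t|\le L$. By interpolation, $\|\varphi^{\pm T_0}-\id\|_1\le\delta^{1/2}\e^{-a}$.

Put $Q=\delta^{-1/4}$. Since $D$ is large, \eqref{many} applies to $\varphi^{mT_0}$ for $|m|\le Q$. Together with \eqref{comp}, it gives
\begin{equation}\label{long}
\|\varphi^t\|_1\le\e^{-a},\qquad\|\varphi^t\|_k\lesssim Q\e^{-ak}\qquad(|t|\le QT_0+1).
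\end{equation}
By Dirichlet's theorem, there are integers $1\le m\le Q$ and $q$ with $|mT_0-q|\le1/Q$. Then $1\le q\le QT_0+1\le\e^{-D}$. By \eqref{err} and \eqref{long}, for $0\le j<q$,
$$
\|e_j-\id\|_1\lesssim\|\varphi^{-j}\|_2\,\|e-\id\|_1\,\|\varphi^j\|_1\le Q\e^{K-a}.
$$
Hence $\sum_{j<q}\|e_j-\id\|_1\le\e^{K-2D}\le\delta$. Now \eqref{prod} and \eqref{per} give
$$
\e':=\|g^q-\id\|_0\le Q^{-1}+Q\delta\e^{-a}+\delta\le\e^{D/5}.
$$

It remains to bound $\|g^q\|_r$. Both $Q$ and $q$ are at most $\e^{-r}$. By \eqref{comp}, \eqref{long} and admissibility, we get first $\|e\|_r\lesssim\e^{-ar}$ and then $\|e_j\|_r\lesssim\e^{-ar}$. By \eqref{many}, the map $e_{q-1}\circ\dots\circ e_0$ has bounded $C^1$ norm and $C^r$ norm $\lesssim\e^{-ar}$. One more application of \eqref{comp} gives $\|g^q\|_r\le\e^{-ar}$. This last $a$ is absolute, so we may assume $D\ge\max\{40a,10\}$. Then $\e'\le\e^2$ and, if $\e'>0$,
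$$
\|g^q\|_r\le\e^{-Dr/40}\le(\e')^{-r/8}.\qedhere
$$
\end{proof}

\section{Properties of Hamiltonian Flows}

We prove the three lemmas used above. The first is a finitely differentiable form of the classical averaging of maps near the identity; compare \cite{N}.

\begin{Lemma}\label{flow}
For every admissible $g$ of size $\e$, there is $H\in C^\infty(S^2)$ satisfying \eqref{X} and \eqref{err}.
\end{Lemma}

\begin{proof}
Put $\nu=\e^{1/4}$, and write $w=O_m(\eta)$ if $\|w\|_k\lesssim\eta\nu^{-k}$ for $0\le k\le m$. For a vector field or a displacement, this means that the $C^m$ norm is $\lesssim\eta/\nu$ in charts dilated by $1/\nu$. The estimates for flows and compositions below are Taylor's formula in these charts. Let $\varphi_X$ denote the time-one map of $X$.

For $0\le j\le4K$, we construct divergence free fields $X_j$ such that, with $m=r-2j$ and $\eta=\e^{1+j/2}$,
$$
X_j=O_m(\e),\qquad\varphi_{X_j}^{-1}\circ g-\id=O_m(\eta).
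$$
By \eqref{interp}, we can take $X_0=0$. Given $X_j$, write $\varphi_{X_j}^{-1}\circ g(x)=\exp_xw(x)$ with $w=O_m(\eta)$. This map has Jacobian one, so $\dv w=O_{m-1}(\eta^2/\nu^2)$. The operator $\nabla\Delta^{-1}$ is bounded in each $C^k$ norm on functions of mean zero. So the divergence free field $w'=w-\nabla\Delta^{-1}\dv w$ satisfies $w'-w=O_{m-1}(\eta^2/\nu^2)$. Therefore
$$
\varphi_{w'}-\exp w=O_{m-2}(\eta^2/\nu^2),\qquad
\varphi_{X_j+w'}-\varphi_{X_j}\circ\varphi_{w'}=O_{m-2}(\e\eta/\nu).
$$
Both errors are $O_{m-2}(\e^{1/2}\eta)$, so we can take $X_{j+1}=X_j+w'$.

On $S^2$, the field $X_{4K}$ has a Hamiltonian $H_0$ of mean zero, with $\|H_0\|_1\lesssim\e$ and $\|H_0\|_{4K}\lesssim\e^{1-K}$. Apply a standard smoothing operator at scale $\e$ \cite[Appendix A]{H}. The resulting function $H$ satisfies $\|H\|_{k+1}\lesssim\e^{-k}$ for all $k$, and
$$
\|H-H_0\|_{l+2}\lesssim\e^{4K-l-2}\|H_0\|_{4K}\lesssim\e^{2K-1}.
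$$
Its field satisfies $X=O_{l+1}(\e)$ and $\varphi_X^{-1}\circ g-\id=O_l(\e^{2K-1})$. Since $K\ge l\ge4$, this gives \eqref{err} and $\|X\|_3\le1$. Finally, $\|X\|_0\ge\|\varphi_X-\id\|_0\ge\e/2$.
\end{proof}

The other two lemmas use the following bound. Along any orbit on which $|X|\ge v>0$,
\begin{equation}\label{shear}
\|D\varphi^t\|\lesssim(1+|t|)\,v^{-4}.
\end{equation}
To see this, let $W_0=\nabla H/|\nabla H|^2$. The flow preserves $X$ and $dH$, so $D\varphi^tW_0=W_0+\sigma_tX$, where $|\dot\sigma_t|=|[X,W_0]|/|X|\lesssim v^{-2}$. The vectors $X$ and $W_0$ are orthogonal, with lengths between $v$ and $1/v$, and \eqref{shear} follows.

\begin{Lemma}\label{twist}
Assume \eqref{X} and \eqref{err}. If $X$ has a twisting orbit, then $g$ has property {\rm(a)} of Theorem B.
\end{Lemma}

\begin{proof}
Move the orbit by the flow of $W_0$ for times of modulus at most $\delta^3$. This sweeps out an annulus of closed orbits with speeds at least $\delta/2$. Their periods lie in $[T/2,2T]$, since $|\dv W_0|\lesssim\delta^{-2}$ there. By \eqref{shear}, \eqref{X} and the variational equations, the derivatives of the flow up to order $l+3$ are at most $\delta^{-a}$ on this annulus for $|t|\le2L$.

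Let $\vartheta\in\T$ be the time from a fixed orbit of $W_0$, divided by the period. Define $I$ by $dI=T\,dH$, with $I=0$ on the twisting orbit. These coordinates preserve area, and
$$
\varphi^t(\vartheta,I)=(\vartheta+t\Omega(I),I),\qquad\Omega=1/T,\qquad|\Omega'(0)|=|T'|/T^3\ge\delta^2 .
$$
By the implicit function theorem, there is an absolute constant $b$ such that the coordinates are defined for $|I|\le\delta^b$, and they, their inverse and $\Omega$ have $C^{l+2}$ norms at most $\delta^{-b}$.

Set $m=\lceil\delta^{-b-5}\rceil$, $w=1/(m\Omega'(0))$ and $y=I/w$. Then $\delta^{2b+6}\le|w|\le\delta^{b+3}$. On $|y|\le3$, the map $\varphi^m$ differs from
$$
(\vartheta,y)\mapsto(\vartheta+m\Omega(0)+y,\ y)
$$
by $\lesssim mw^2\delta^{-b}\le\delta$ in $C^l$. In the same coordinates, the maps $e_j$, $0\le j<m$, are $\e^K\delta^{-a}$-close to the identity in $C^l$. If $K/D$ is large, \eqref{prod} shows that $g^m$ is $\kappa$-close in $C^l$ to the displayed map on $|y|\le1$. It is exact, because the circle $y=0$ bounds a disc in $S^2$ whose image has the same area. The twist theorem applies.
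\end{proof}

\begin{Lemma}\label{periodic}
Assume \eqref{X}. If $X$ has no twisting orbit, then \eqref{per} holds for some $T_0$ with $1\lesssim T_0\le L/2$.
\end{Lemma}

\begin{proof}
\emph{Step 1: slow points.}
Let $\mathcal C$ be the set of zeros $p$ of $X$ with $|\det DX(p)|\ge L^{-2}/2$. Suppose that $x$ lies on a closed orbit of period $T\le L$, and that $0<s=|X(x)|\le L^{-7}$. We claim that $x$ is at distance $\lesssim L^2s$ from $\mathcal C$.

Use an area preserving chart of unit size centered at $x$, and let $M=DX(0)$, a matrix of trace zero. Suppose that $|\det M|\le L^{-2}$. The eigenvalues $\pm\mu$ then satisfy $|\mu|L\le1$, so $\|e^{tM}\|\lesssim L$ for $0\le t\le L$. With $E_t=\int_0^te^{\tau M}d\tau$, the orbit satisfies
$$
z(t)=E_tX(0)+\int_0^te^{(t-\tau)M}\,O(|z(\tau)|^2)\,d\tau .
$$
Since $L^4s$ is small, a continuity argument gives $|z(t)|\lesssim L^2s$ for $t\le L$. At $t=T$, the integral is therefore $\lesssim TL^5s^2$. On the other hand, $\det E_T=(2\sinh(\mu T/2)/\mu)^2\gtrsim T^2$ and $\|E_T\|\lesssim TL$, so $|E_TX(0)|\gtrsim Ts/L$. This contradicts $z(T)=0$. Hence $|\det M|>L^{-2}$ and $\|M^{-1}\|\lesssim L^2$. The inverse function theorem gives a zero of $X$ at distance $\lesssim L^2s$, and this zero belongs to $\mathcal C$. The claim is proved.

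The points of $\mathcal C$ are at mutual distances $\gtrsim L^{-2}$, so their number is $\lesssim L^4$. At each of them, normalize the Hessian by a linear map and rescale by a fixed power of $\e$. This makes $H$ close in $C^4$ to its quadratic part. The Morse lemma then gives disjoint charts $z=(x,y)$, $|z|<R=\e^a$, centered at the points $p\in\mathcal C$, in which
$$
H-H(p)=xy\quad\text{(saddle)}\qquad\text{or}\qquad H-H(p)=\pm|z|^2\quad\text{(center)}.
$$
The charts and their inverses have $C^2$ norms at most $\e^{-a}$. In them, $\e^a|z|\le|X|\le\e^{-a}|z|$. By the claim, on a nonconstant closed orbit of period at most $L$,
\begin{equation}\label{fast}
|X|\ge\e^a\quad\text{outside the discs }|z|<R/4 .
\end{equation}

\smallskip
\emph{Step 2: a family of orbits.}
By \eqref{X}, the range of $H$ has length $\gtrsim\e^2$. By the coarea formula, the sum of the periods on a regular level, integrated over all levels, is at most $4\pi$. So the regular values for which this sum exceeds $L/2$ have measure $\lesssim\e^3$. The values within $\e^{20}$ of $H(\mathcal C)$ have measure $\lesssim\e^8$. By Sard's theorem, there is a closed orbit $\gamma_{c_0}$, of period $T_0\le L/2$, on a regular level $c_0$ with
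\begin{equation}\label{gap}
|c_0-H(p)|\ge\e^{20}\qquad(p\in\mathcal C).
\end{equation}
By \eqref{fast} and \eqref{gap}, its minimal speed is at least $\e^a$, which exceeds $\delta$.

Continue it to a family of closed orbits $\gamma_c\subset H^{-1}(c)$, $c\ge c_0$. The family continues as long as the minimal speed is at least $\delta$, and $H$ is bounded. So there is a first value $c_1$ at which the minimal speed equals $\delta$. No orbit is twisting, so $|T'|<\delta$ on $[c_0,c_1]$ as long as $T\le L$. By continuity,
\begin{equation}\label{iso}
|T'(c)|<\delta,\qquad|T(c)-T_0|\lesssim\delta\qquad(c_0\le c\le c_1).
\end{equation}

\smallskip
\emph{Step 3: the family stays away from saddles.}
Let $c\in[c_0,c_1]$. If $\gamma_c$ meets a center chart, it is a circle in that chart. We show that otherwise its minimal speed is at least $\e^a$.

Suppose that $\gamma_c$ meets the chart of a saddle $p$. Then $H(p)\notin[c_0,c]$. Indeed, otherwise a radial segment would join $\gamma_c$ to $p$ inside $H^{-1}([c_0,c])$. But the union of the $\gamma_{c'}$, $c_0\le c'\le c$, is a connected component of that set and contains no critical point. By \eqref{gap}, one of two cases therefore holds on $\gamma_c$ in this chart: either $xy<0$, or $xy\ge\e^{20}$ and hence $|z|\ge\e^{10}$.

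For any vector field $W$ near $\gamma_c$ with $dH(W)=1$, differentiating the area swept out by $\gamma_c$ twice gives
$$
T'(c)=\oint_{\gamma_c}\dv W\,dt .
$$
Take $W=(y\partial_x+x\partial_y)/|z|^2$ on the discs $|z|<R/2$ of the saddle charts and $W=W_0$ outside these charts, interpolating by a cutoff function. On these discs,
$$
\dv W=-\frac{4xy}{|z|^4}+O\Big(\frac{\e^{-a}}{|z|}\Big),
$$
where the error comes from the area density. Elsewhere on $\gamma_c$ we have $|\dv W|\le\e^{-a}$, by \eqref{fast}. The main term is positive in the first case above, and has modulus at most $\e^{-a}$ in the second.

Let $\varrho$ be the infimum of $|z|$ on $\gamma_c$ over all saddle charts, and suppose that $\varrho<\min\{\e^{10},R/8\}$. It is attained at a vertex of a hyperbola $xy=-\varrho^2/2$. The orbit spends time at least $\e^a$ on the arc $|z|\le2\varrho$ through this vertex, and there the main term is at least $1/(8\varrho^2)$. Since $T\le L$, we obtain
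$$
\delta>T'(c)\ge\e^a\varrho^{-2}-\e^{-a}\varrho^{-1}.
$$
This forces $\varrho\ge\e^a$ for a larger absolute $a$. Together with \eqref{fast}, it gives the required bound on the speed.

\smallskip
\emph{Step 4: conclusion.}
Since $D$ is large, Step 3 shows that $\gamma_{c_1}$ is a circle in a center chart. It bounds an invariant disc whose diameter, and the speed in which, are at most $\delta\e^{-a}$. This disc cannot contain $\gamma_{c_0}$, so it lies on the side of $\gamma_{c_1}$ opposite to the family. Repeat the argument for $c\le c_0$, replacing $H$ by $-H$. We obtain an annulus of closed orbits capped by two such discs. Their union is a closed surface, hence all of $S^2$. By \eqref{iso} on the annulus, and by the bound on the diameters in the discs, $\|\varphi^{T_0}-\id\|_0\le\delta\e^{-a}$.

In a center chart, $X=\omega(z)(-y,x)$ with $\|\omega\|_1\le\e^{-a}$. So $DX$ is a skew-symmetric matrix plus $O(\e^{-a}|z|)$, and $|z|$ is constant along orbits. By Gronwall's inequality, the derivative of $\varphi^t$ in the chart has norm at most $2$ for $|t|\le L$ and $|z|\le\e^{a'}$, where $a'$ is a suitable absolute constant. On all other orbits the speed is at least $\e^a$, by Step 3 and the bounds in the charts, and \eqref{shear} applies. Hence $\|\varphi^t\|_1\le\e^{-a}$ for $|t|\le L$.
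\end{proof}

\begin{thebibliography}{AFLXZ}

\bibitem[AFLXZ]{AFLXZ} A. Avila, B. Fayad, P. Le Calvez, D. Xu and Z. Zhang, \emph{On mixing diffeomorphisms of the disc}, Invent. Math. 220 (2020).

\bibitem[ASV]{ASV} A. Avila, J. Santamaria and M. Viana, \emph{Holonomy invariance: rough regularity and applications to Lyapunov exponents}, Ast\'erisque 358 (2013).

\bibitem[AV]{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem[BGH]{BGH} P. Berger, N. Gourmelon and M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.

\bibitem[BT]{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).

\bibitem[BW1]{BW1} K. Burns and A. Wilkinson, \emph{Stable ergodicity of skew products}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

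\bibitem[BW2]{BW2} K. Burns and A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010).

\bibitem[DHP]{DHP} D. Dolgopyat, H. Hu and Ya. Pesin, \emph{An example of a smooth hyperbolic measure with countably many ergodic components}, Proc. Sympos. Pure Math. 69 (2001).

\bibitem[DP]{DP} D. Dolgopyat and Ya. Pesin, \emph{Every compact manifold carries a completely hyperbolic diffeomorphism}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[FK]{FK} B. Fayad and R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.

\bibitem[H]{H} L. H\"ormander, \emph{The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. 62 (1976).

\bibitem[HT]{HT} H. Hu and A. Talitskaya, \emph{A hyperbolic diffeomorphism with countably many ergodic components near identity}, arXiv preprint (2006).

\bibitem[K]{K} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).

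\bibitem[KL]{KL} A. Katok and J. Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).

\bibitem[Ko]{Ko} J. Koml\'os, \emph{A generalization of a problem of Steinhaus}, Acta Math. Acad. Sci. Hungar. 18 (1967).

\bibitem[L]{L} V. Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.

\bibitem[M1]{M1} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen (1962).

\bibitem[M2]{M2} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem[N]{N} A. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).

\bibitem[OP]{OP} D. Obata and M. Poletti, \emph{On the genericity of positive exponents of conservative skew products with two-dimensional fibers}, arXiv:1809.03874.

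\bibitem[P]{P} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

\bibitem[Po]{Po} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982).

\bibitem[SX]{SX} R. Saghin and Z. Xia, \emph{Geometric expansion, Lyapunov exponents and foliations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem[SW]{SW} M. Shub and A. Wilkinson, \emph{Pathological foliations and removable zero exponents}, Invent. Math. 139 (2000).

\bibitem[W]{W} A. Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque 358 (2013); arXiv:0809.4862.

\end{thebibliography}

\end{document}
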